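\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{mthm}{Main Theorem}
\theoremstyle{definition}
\newtheorem{mydef}[thm]{Definition}
\newtheorem*{assumptions}{Standing Assumptions}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\reals}{\mathbb{R}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dist}{dist}

\title[Ergodicity in nonpositive curvature]{Ergodicity of billiards with corner points
and of geodesic flows in nonpositive curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Billiards and geodesic flows are known to be ergodic when curvature produces enough
expansion. If the curvature may vanish, the trajectories which see too little of it could
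in principle fill a set of positive measure, or split the phase space.

We prove that the geodesic flow of every closed rank one manifold of nonpositive curvature
is ergodic for the Liouville measure. We also prove that the billiard in a polyhedron of any
dimension is ergodic if its reflection group is infinite and irreducible, and that a planar
billiard with flat and dispersing walls, corner points and no cusps is ergodic unless it is
a rational polygon.
\end{abstract}

\maketitle

\section{Introduction}

The theory of dispersing billiards rests on a competition between curvature, which stretches
unstable curves, and singularities, which cut them. De Simoi and T\'oth \cite{DT} proved an
expansion estimate which decides this competition for planar tables with corner points,
bounded horizon and no cusps. It is essential there that every wall is curved. When the
curvature is only required to have the dispersing sign, a trajectory may never be expanded,
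and ergodicity itself is in question. This difficulty has three classical forms.

In a polygon or a polyhedron there are corners and no curvature. Kerckhoff, Masur and Smillie
\cite{KMS} proved ergodicity for a residual set of polygons, and Vorobets \cite{Vo} gave
explicit examples. The case of all irrational triangles is settled in the recent preprint
\cite{OAI}.

In a planar table with both flat and dispersing walls, Chernov and Sim\'anyi \cite{CS} proved
local ergodicity near trajectories which meet a dispersing wall. This does not say whether
almost every trajectory meets one, or whether the resulting components coincide.

On a closed manifold of nonpositive curvature there is curvature and there are no corners. If
the manifold has rank one, the geodesic flow is ergodic on the open set of regular vectors, by
Pesin \cite{Pe}, Ballmann and Brin \cite{BB} and Burns \cite{Bu}. Whether the remaining
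vectors have Liouville measure zero is a long-standing problem (see \cite{BK}), even for
surfaces of genus two. The answer was known to be positive for real analytic metrics, and for
surfaces on which the set of negative curvature has finitely many components \cite{Wu,WLW}.
Knieper \cite{Kn} solved the corresponding problem for the measure of maximal entropy.

In this paper we prove ergodicity in all three settings, the first and the third in every
dimension. The expansion estimate is replaced by an \emph{energy estimate}. Let $g$ be a
function of position and direction, $Xg$ its derivative along the flow, $\nabla g$ its
gradient in the position, and $g_m$ its spherical harmonic of degree $m$ in the direction.
In nonpositive curvature,
\begin{equation}\label{e_energy}
  \|\nabla g_m\|^2\le C_m\,\|Xg\|\,\|\nabla g\|.
\end{equation}
Suppose that we can blur the indicator of an invariant set at a spatial scale $\eps$, in such
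a way that the result is almost constant along trajectories for a time $1/\eps$. The powers of
$\eps$ then cancel on the right of \eqref{e_energy}. What remains is the measure of the
blurred region, and this tends to zero. So the set does not depend on the position. Most of
the work lies in constructing the blurred function, first near corners and then near
geodesics which are neutral in some directions and hyperbolic in others.

Let us indicate the origin of the tools. Estimate \eqref{e_energy} is obtained by summing the
identities of Guillemin and Kazhdan \cite{GK}, in the form given to them in all dimensions by
Paternain, Salo and Uhlmann \cite{PSU}. It may be viewed as a global version of velocity
averaging \cite{GLPS}. Angular Fourier modes were used on flat surfaces by Forni and Moll
\cite{FM}. The long ellipsoids of Section~\ref{s_proofs} come from the Teichm\"uller
deformation used in \cite{KMS}, and testing a closed set through its normals is an idea of
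Bony \cite{Bo}. We know only the statement of \cite{OAI}, and for triangles we claim neither
priority nor a different method.

Our argument gives no rate of mixing, and it does not treat billiards with curved walls in
dimension three or more.

\section{Definitions}\label{s_definitions}

In this section we fix the notation and quote the known results that we need. We then state
three technical lemmata and deduce the Main Theorem from them.

Let $M$ be a connected smooth Riemannian manifold of dimension $n\ge2$, without boundary and
with nonpositive sectional curvature. We write $u=(x,v)$ for a point of the unit tangent
bundle $SM$, $\mu$ for the Liouville measure and $\Phi^t$ for the geodesic flow. The norm of
$L^2(\mu)$ is denoted by $\|\cdot\|$.

\begin{assumptions}
The manifold $M$ is of one of the following two kinds.
\begin{itemize}
\item[(F)] $M$ is flat, its metric completion $\overline M$ is compact, and the set of
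  points within distance $r$ of $\Sigma=\overline M\setminus M$ has volume at most $Cr^2$ for
  all $r>0$.
\item[(C)] $M$ is closed.
\end{itemize}
\end{assumptions}

Under (F) almost every geodesic is defined for all times; see \eqref{e_tube} below.

A \emph{polyhedron} is a finite union of $n$-simplices in $\reals^n$ with connected interior.
It need not be convex. Its \emph{reflection group} $G\subset O(n)$ is generated by the linear
parts of the reflections in its walls. Glue two copies of the polyhedron along their open
walls and discard the faces of codimension two or more. The result satisfies (F), and its
geodesic flow covers the billiard flow.

A \emph{planar table} is a compact connected domain of $\reals^2$ or $\mathbb T^2$ bounded by
finitely many $C^3$ walls, with simple corner points and no cusps, as in \cite{DT}. We allow
each wall to be either straight, or dispersing with curvature bounded away from zero. No
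condition is imposed on the horizon. The table is a \emph{rational polygon} if all its walls
are straight and $G$ is finite.

For a function $g$ on $SM$, let $\nabla g(x,v)\in T_xM$ be its gradient when $x$ moves and $v$
is parallel transported. Then $Xg=\ip{\nabla g}{v}$ is the derivative along the flow. Put
$\nabla^\perp g=\nabla g-(Xg)v$. The gradient and the divergence on the sphere $S_xM$ are
denoted by $\nabla^{\rm v}$ and $\operatorname{div}^{\rm v}$. Expand $g=\sum_{m\ge0}g_m$ in
spherical harmonics on each sphere. Parallel transport is an isometry, so
\begin{equation}\label{e_parseval}
  \|\nabla g\|^2=\sum_m\|\nabla g_m\|^2.
\end{equation}
Moreover $X=X_++X_-$, where $X_\pm$ changes the degree by $\pm1$. With $R$ the curvature
tensor, we set
\[
  \cK=\cK_u=-R(\cdot,v)v,\qquad [a]=[a]_u=\ip{\cK_ua}{a}^{1/2}.
\]
The operator $\cK$ is symmetric and nonnegative, so $[\,\cdot\,]$ is a seminorm on $T_xM$.

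\begin{lem}[Pestov identity, see {\cite[Section 3]{PSU}}]\label{l_pestov}
If $h$ is smooth, compactly supported and of degree $m$, then
\begin{gather}
  (2m+n-1)\|X_+h\|^2=(2m+n-3)\|X_-h\|^2+\|\nabla^\perp h\|^2
     +\int[\nabla^{\rm v}h]^2\,d\mu,\label{e_pestov}\\
  \operatorname{div}^{\rm v}\nabla^\perp h=-(m+n-1)X_+h+(m-1)X_-h.\label{e_div}
\end{gather}
\end{lem}

Assume now (C). We identify a tangent vector to $SM$ with the initial data
$(a,b)=(J(0),J'(0))$ of a Jacobi field. The \emph{neutral space} $N(u)\subset T_xM$ consists
of the vectors whose parallel transport along the geodesic of $u$ lies in $\ker\cK$ at all
times. These are the parallel Jacobi fields, and $v$ is one of them. We say that $u$ is
\emph{regular} if $\dim N(u)=1$, and \emph{singular} otherwise. The singular set is closed and
invariant. The manifold has \emph{rank one} if there is a regular vector. For a surface, this
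means that the curvature is not identically zero.

\begin{lem}[Stable Jacobi fields, see {\cite[Chapter IV]{Ba}}]\label{l_jacobi}
For each $a\perp v$ there is a unique Jacobi field with $J(0)=a$ which is bounded for
$t\ge0$, and a unique one which is bounded for $t\le0$. Their initial derivatives are $-U^sa$
and $U^ua$, where $U^s$ and $U^u$ are symmetric nonnegative operators on $v^\perp$ depending
continuously on $u$. The norm of the first field is nonincreasing, and
$\ker(U^s+U^u)=N(u)\cap v^\perp$.
\end{lem}

\begin{lem}[Stable manifolds, see \cite{BP}]\label{l_pesin}
For almost every $u$, the set $W(u)$ of points whose orbits converge exponentially fast to the
orbit of $u$ is an injectively immersed smooth manifold. Its tangent space at $u$ is the space
$E^-(u)$ of vectors with negative Lyapunov exponent. If $A\subset SM$ has full measure, then
for almost every $u$ the set $A$ has full volume in $W(u)$.
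\end{lem}

\begin{lem}[The regular set \cite{Pe,BB,Bu}]\label{l_regular}
If $M$ has rank one, the restriction of the geodesic flow to the regular set is ergodic for
$\mu$, and in fact Bernoulli.
\end{lem}

The last result that we quote is used only for planar tables.

\begin{lem}[Local ergodicity \cite{CS}]\label{l_local}
In a planar table, consider a nongrazing collision at an interior point of a dispersing wall.
If its trajectory contains at most one grazing or corner collision, then a neighborhood of it
belongs, modulo a null set, to a single ergodic component.
\end{lem}

We now introduce the notions on which the proof is based.

\begin{mydef}
A real function $g\in L^2(\mu)$ is \emph{admissible} if its weak gradient $\nabla g$ is in
$L^2$ and $g$ vanishes outside a compact subset of $SM$. A function $f\in L^2(\mu)$ is
\emph{slow} if there are admissible functions $g^j$ such that
\[
  \|g^j-f\|\to0\qquad\text{and}\qquad\|Xg^j\|\,\|\nabla g^j\|\to0.
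\]
It is \emph{parallel} if every $f_m$ is invariant under parallel transport along all curves.
\end{mydef}

\begin{lem}[Energy estimate]\label{l_energy}
Every admissible function satisfies \eqref{e_energy}, with $C_m$ depending only on $m$ and
$n$. Consequently, every slow function is parallel.
\end{lem}

\begin{lem}\label{l_corner}
Under \textup{(F)}, every bounded invariant function is slow.
\end{lem}

\begin{lem}\label{l_curved}
Under \textup{(C)}, the indicator of every closed invariant set is slow.
\end{lem}

These three lemmata are proved in the next section. With them at hand we can prove the

\begin{mthm}\leavevmode
\begin{enumerate}[\upshape(a)]
\item If $M$ is a closed smooth manifold of nonpositive curvature and rank one, then the
  singular set has Liouville measure zero, and the geodesic flow is ergodic and Bernoulli.
  This applies to every nonpositively curved closed surface of negative Euler characteristic.
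\item Every measurable first integral of the billiard flow in a polyhedron is a $G$-invariant
  function of the velocity. The flow is ergodic if and only if $G$ is infinite and acts
  irreducibly on $\reals^n$.
\item The billiard flow in a planar table is ergodic if and only if the table is not a
  rational polygon.
\end{enumerate}
\end{mthm}

\begin{proof}
(a) Let $f$ be the indicator of the singular set. By Lemmata~\ref{l_curved}
and~\ref{l_energy}, it is parallel. Since $M$ has rank one, its universal cover is neither a
Riemannian product nor a symmetric space of higher rank. By the Berger--Simons theorem
\cite{Si}, the holonomy group therefore acts transitively on the unit sphere. Hence $f_m=0$
for $m\ge1$, and $f_0$ is constant. As $f$ vanishes on the nonempty open set of regular
vectors, $f=0$ almost everywhere. Lemma~\ref{l_regular} gives the rest.

(b) It is enough to consider a bounded first integral. Its lift to the double of the
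polyhedron is parallel, by Lemmata~\ref{l_corner} and~\ref{l_energy}. Transport in the
interior shows that it depends only on the velocity, and transport across the walls shows that
it is $G$-invariant. Conversely, every $G$-invariant function of the velocity is a first
integral. There are nonconstant ones if $G$ is finite or reducible. There are none otherwise,
because an infinite irreducible group generated by reflections is dense in $O(n)$ \cite{EP}.

(c) If all walls are straight, the proof of (b) applies, and an infinite subgroup of $O(2)$
generated by reflections is dense. Suppose then that the table $Q$ has a dispersing wall.
Divide the dispersing walls into finitely many arcs, each turning by less than $\pi/2$. Along
each arc, glue to $Q$ a copy of the region between the arc and its chord. We call these
regions \emph{pockets}. We obtain an abstract flat surface $P\supset Q$ with polygonal
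boundary, whose double, with the vertices removed, satisfies (F).

The phase points of $P$ whose trajectories enter a given pocket form an invariant set. Its
indicator is parallel, and equals $1$ over an open subset of $P$. Thus almost every trajectory
of $P$ enters every pocket. A trajectory of $Q$ coincides with one of $P$ until it meets a
dispersing wall. So almost every trajectory of $Q$ meets such a wall.

Let $f$ be the indicator of an invariant set for $Q$, and let $\Gamma$ be a dispersing wall.
Only countably many collisions on $\Gamma$ have two or more singular collisions on their
trajectories. Indeed, the trajectories issuing from a corner or from tangencies form strictly
diverging fronts, and those arriving at one form strictly converging fronts, so that two such
families meet transversally (compare \cite[Chapter 4]{ChM}). Removing a countable set does not
disconnect the collision space of $\Gamma$. By Lemma~\ref{l_local}, $f$ is therefore almost
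everywhere equal to a constant $c_\Gamma$ on this space.

Suppose that $c_\Gamma$ takes both values $0$ and $1$. A typical trajectory of $P$ visits
pockets of both kinds. It therefore contains a segment which runs in $Q$ between two
dispersing walls with different constants, is transversal to them, and has only regular
collisions with straight walls in between. All nearby segments have the same properties. They
form a set of trajectories of $Q$ of positive measure, which contradicts the invariance of
$f$. Hence $f$ is constant.
\end{proof}

\begin{cor}
Consider $n\ge2$ point masses $m_1,\dots,m_n$ on a segment, colliding elastically with each
other and with the endpoints. The flow on an energy surface is ergodic unless the ratios
$(m_2/m_1,\dots,m_n/m_1)$ belong to a certain countable set.
\end{cor}

\begin{proof}
In the kinetic energy metric, this is the billiard in a simplex. Consecutive walls are not
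orthogonal, so $G$ is irreducible. The angles between consecutive walls determine the mass
ratios one after the other. If $G$ is finite, all these angles are rational multiples of
$\pi$.
\end{proof}

\section{Proof of main technical lemmata}\label{s_proofs}

We begin with the energy estimate. The point is that the constants arising from
Lemma~\ref{l_pestov} have a convergent product.

\begin{proof}[Proof of Lemma~\ref{l_energy}]
Each $g_m$ is a compactly supported $H^1$ section of a vector bundle of finite rank over $M$.
So Lemma~\ref{l_pestov} applies to it, by approximation. Put $A_m=\|X_+g_m\|^2$ and
$B_m=\|X_-g_m\|^2$, and note that $B_0=0$. The last term of \eqref{e_pestov} is nonnegative,
and hence
\begin{equation}\label{e_A}
  \|\nabla g_m\|^2=A_m+B_m+\|\nabla^\perp g_m\|^2\le C_mA_m.
\end{equation}

The spherical Laplacian has eigenvalue $j(j+n-2)$ in degree $j$. Project $\nabla^\perp g_m$
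orthogonally onto the spherical gradients. By \eqref{e_div} we get, for $m\ge2$,
\[
  \|\nabla^\perp g_m\|^2\ge\frac{m+n-1}{m+1}\,A_m+\frac{m-1}{m+n-3}\,B_m.
\]
Inserting this in \eqref{e_pestov} gives
\[
  \Big(2m+n-3+\frac{m-1}{m+n-3}\Big)B_m\le\Big(2m+n-1-\frac{m+n-1}{m+1}\Big)A_m.
\]
Both coefficients are $2m+n-2+O(1/m)$. Thus $B_m\le(1+Cm^{-2})A_m$ for $m\ge2$.

Since $(Xg)_{m+1}=X_+g_m+X_-g_{m+2}$, we have
\[
  e_m:=A_m-B_{m+2}=\int(Xg)_{m+1}\,(X_+g_m-X_-g_{m+2})\,d\mu.
\]
By \eqref{e_parseval}, $\sum_m(A_m+B_m)\le\|\nabla g\|^2$. It follows that $A_m\to0$, and that
$\sum_m|e_m|\le\sqrt2\,\|Xg\|\,\|\nabla g\|$. We now iterate the inequality
\[
  A_m\le\big(1+C(m+2)^{-2}\big)A_{m+2}+|e_m|
\]
and obtain $A_m\le C\|Xg\|\,\|\nabla g\|$. Together with \eqref{e_A}, this proves
\eqref{e_energy}.

If $f$ is slow, then $g^j_m\to f_m$ and $\nabla g^j_m\to0$ in $L^2$. So $f_m$ has zero weak
covariant derivative, and is a parallel section.
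\end{proof}

In the flat case, mollifying in the position preserves invariance exactly, except near
$\Sigma$. We remove the trajectories which pass near $\Sigma$ by a logarithmic cutoff, in a
metric strongly stretched along the flow.

\begin{proof}[Proof of Lemma~\ref{l_corner}]
We first observe that, for $0<\delta\le L$,
\begin{equation}\label{e_tube}
  \mu\{u:\ \text{the geodesic of $u$ comes within $\delta$ of $\Sigma$ for some }|t|\le L\}
  \le C\delta L.
\end{equation}
Indeed, such a geodesic either starts within $2\delta$ of $\Sigma$, or spends a time at least
$\delta$ within $2\delta$ of $\Sigma$ during $[-L,L]$. That neighborhood has measure at most
$C\delta^2$, and the flow preserves $\mu$ where it is defined.

Let $f$ be invariant, with $|f|\le1$. Where $\dist(x,\Sigma)>\eps$, let $f^\eps$ be the
convolution of $f$ in $x$, at fixed $v$ in a flat chart, with a smooth radial kernel supported
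in the ball of radius $\eps$. Then $Xf^\eps=0$. Translations are continuous in $L^2$ on
compact subsets, and the volume near $\Sigma$ is small. Therefore
\[
  \eta:=\eps+\int_{\dist(x,\Sigma)>\eps}
  \big(|f^\eps-f|^2+\eps^2|\nabla f^\eps|^2\big)\,d\mu\longrightarrow0
  \qquad(\eps\to0).
\]
Put $T=\eta/\eps$, so that $T\ge1\ge\eps$. Let $\rho(x,v)$ be the supremum of those $r$ for
which $\exp_x$ is defined on the ellipsoid
\[
  O_r=\{tv+y:\ y\perp v,\ t^2/T^2+|y|^2/\eps^2<r^2\}.
\]
On this convex set $\exp_x$ is a local isometry. So the triangle inequality for the norm
defining $O_r$ gives
\begin{equation}\label{e_rho}
  |X\rho|\le1/T,\qquad|\nabla\rho|\le1/\eps.
\end{equation}

Suppose that $\rho(u)<r$. There is then a vector $tv+y$ on the boundary of $O_{\rho(u)}$ such
that $\exp_x(s(tv+y))$ approaches $\Sigma$ as $s\uparrow1$. The point $\exp_x(stv)$ lies
within $|y|$ of it, and $|y|<r\eps$, $|t|<rT$. By \eqref{e_tube},
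\begin{equation}\label{e_rhoTail}
  \mu\{\rho<r\}\le Cr^2\eps T=Cr^2\eta.
\end{equation}

Fix $\Lambda\ge2$. Let $\Psi(r)$ be $0$ for $r\le2$, be $\log(r/2)/\log\Lambda$ for
$2\le r\le2\Lambda$, and be $1$ afterwards. Put $g=\Psi(\rho)f^\eps$. This function vanishes
where $\dist(x,\Sigma)<2\eps$, and it is admissible. By \eqref{e_rhoTail}, $g\to f$ in $L^2$ as
$\eps\to0$. Summing \eqref{e_rhoTail} over dyadic values of $r$, we also find
$\int\Psi'(\rho)^2\,d\mu\le C\eta/\log\Lambda$. With \eqref{e_rho}, this yields
\[
  \|Xg\|^2\le\frac{C\eta}{T^2\log\Lambda},\qquad\|\nabla g\|^2\le\frac{C\eta}{\eps^2}.
\]
Since $\eta=\eps T$, we have $\|Xg\|^2\|\nabla g\|^2\le C/\log\Lambda$, with $C$ independent of
$\eps$ and $\Lambda$. Let first $\eps\to0$ and then $\Lambda\to\infty$.
\end{proof}

For the rest of the paper we assume (C). Let $F$ be the support of the restriction of $\mu$ to
a closed invariant set. Then $F$ is closed and invariant, and it differs from the given set by
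a null set. We may assume that it is not empty.

Hyperbolicity enters only through the next lemma, which says that $F$ has no boundary in the
hyperbolic directions. It is important that the lemma holds at \emph{every} point of $F$,
whatever the dimension of the neutral space there.

\begin{lem}\label{l_normal}
Let $\varphi$ be a $C^1$ function whose restriction to $F$ has a local minimum at $u_0$. Then
$d\varphi(a,b)=0$ at $u_0$ for all $a,b\in N(u_0)^\perp$.
\end{lem}

\begin{proof}
We first check that, for almost every $u$,
\begin{equation}\label{e_stable}
  E^-(u)=\{(a,-U^sa):\ a\perp N(u)\}.
\end{equation}
By Oseledets' theorem, the invariant bundle $\{(a,-U^sa):a\perp v\}$ splits as
$E^-\oplus E^0$, where $E^0$ has zero exponents. Use $|a|$ as the norm on this bundle. The
logarithmic derivative of the volume on $E^0$ is minus the trace of the form $\ip{U^sa}{a}$
restricted to $E^0$. It is nonpositive and has zero time averages, so it vanishes almost
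everywhere. Hence $E^0$ consists exactly of the parallel Jacobi fields orthogonal to $v$. The
scalar product of a decaying Jacobi field with a parallel one is affine in time and tends to
zero, so it vanishes. Comparing dimensions, we get \eqref{e_stable}.

By Lemma~\ref{l_pesin}, for almost every $u$, almost every point of $W(u)$ is recurrent and
satisfies \eqref{e_stable}. If $u\in F$, a recurrent point of $W(u)$ belongs to $F$, since its
orbit is asymptotic to $F$. Thus $W(u)\subset F$ for almost every $u\in F$.

Next, $W(u)$ is complete for almost every $u$. Measure its tangent vectors by $|a|$. Let
$r(u)\in(0,\infty]$ be the infimum of the lengths of the curves in $W(u)$ which start at $u$
and leave every compact subset of $W(u)$. The flow does not increase these lengths, so
$r\circ\Phi^1\le r$. As $\mu$ is finite and invariant, equality holds almost everywhere. On
the other hand, for a large integer $t$ the map $\Phi^t$ strictly contracts a small ball
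around $u$ in $W(u)$. So $r(\Phi^tu)<r(u)$ if $r(u)$ is finite. Hence $r=\infty$ almost
everywhere.

Now fix $a_0\in N(u_0)^\perp$. By Lemma~\ref{l_jacobi}, the range of $U^s+U^u$ is $N^\perp$ at
every point. We can therefore choose a continuous section $y$ of $v^\perp$ over $SM$ such that
$a=(U^s+U^u)y$ equals $a_0$ at $u_0$. The continuous vector field $\xi=(a,-U^sa)$ is tangent to
almost every $W(u)$ at almost all of its points, by \eqref{e_stable}, and hence at all of
them. By completeness and Peano's theorem, through a dense set of points of $F$ there pass
integral curves of $\xi$ defined on $[-1,1]$ and contained in $F$. By the Arzel\`a--Ascoli
theorem, one such curve passes through $u_0$. So $d\varphi(a_0,-U^sa_0)=0$. Reversing time, we
also get $d\varphi(a_0,U^ua_0)=0$.

Subtracting these two equations shows that $d\varphi(0,b)=0$ for all $b$ in
$(U^s+U^u)N^\perp=N^\perp$. Either equation then gives $d\varphi(a_0,0)=0$.
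\end{proof}

We also need two consequences of the sign of the curvature. Note that $|\cK a|\le C[a]$.

\begin{lem}\label{l_sign}
There is a constant $C$, depending only on $M$, with the following properties.
\begin{enumerate}[\upshape(i)]
\item Let $v$ and $a$ be parallel transported along a geodesic of unit speed, or let $a$ be
  fixed while $v$ moves at unit speed along a great circle of $S_xM$. Then
  $\big|\frac{d}{ds}[a]^2\big|\le C|a|\,[a]$. In particular $[a]$ is $C|a|$-Lipschitz in $s$.
\item If $z,w\in\ker\cK_u$, then $|\ip{R(z,y)v}{w}|\le C|z|\,|w|\,[y]$ for every $y\in T_xM$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) The function $h(s)=[a]^2$ is nonnegative on $\reals$, and $|h''|\le C|a|^2$. Taylor's
formula then gives Glaeser's inequality $(h')^2\le2C|a|^2h$.

(ii) Write $R(a,b,c,d)=\ip{R(a,b)c}{d}$ and $k(a,b)=-R(a,b,b,a)\ge0$. Set
\[
  r_1=R(v,w,y,z),\qquad r_2=R(v,z,y,w),\qquad r_3=R(v,y,w,z).
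\]
The polynomial $k(v+sz,w+ty)$ is nonnegative and vanishes at $s=t=0$. Its quadratic part,
\[
  s^2k(z,w)-2st\,(r_1+r_3)+t^2[y]^2,
\]
is therefore nonnegative. So $|r_1+r_3|\le\Theta$, where $\Theta=k(z,w)^{1/2}[y]$. Exchanging
$z$ and $w$ gives $|r_2-r_3|\le\Theta$. The Bianchi identity reads $r_1-r_2=r_3$. Hence
$3|r_3|\le2\Theta$ and $|r_1|\le2\Theta$. Finally, $R(z,y,v,w)=-r_1$.
\end{proof}

We can now construct the blurred indicator of $F$. Along a parallel Jacobi field, the
curvature at distance $\eps$ is of order $\eps^2$. The natural scales are thus $\eps$ for the
position, $\eps^2$ for the direction and $1/\eps$ for the time. We use a distance to $F$ with
these scales, together with a penalty on displacements which are not neutral.

\begin{proof}[Proof of Lemma~\ref{l_curved}]
Let $u=(x,v)$ and $u'=(x',v')$, with $x'$ close to $x$. Put $q=\exp_x^{-1}x'$. Identify the
tangent spaces along $s\mapsto\exp_x(sq)$, $0\le s\le1$, by parallel transport, and let $R_s$
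be the curvature tensor at the point with parameter $s$. Put $p=v'-v$ and
\begin{equation}\label{e_E}
  E(u,u')=\frac{|q|^2}{\eps^2}+\frac{|p|^2}{\eps^4}+\kappa\,\frac{[q]_u^2}{\eps^4}.
\end{equation}
Here $\kappa\in(0,1]$ is a constant, depending only on $M$, which will be chosen below. For
small $\eps$ define
\[
  g(u')=\max\Big\{0,\ 1-\min_{u\in F}E(u,u')\Big\}.
\]
Only points $u$ with $|q|<\eps$ matter in the minimum. The function $g$ is Lipschitz, equals
$1$ on $F$, and vanishes outside a $C\eps$-neighborhood of $F$. As $F$ is closed, $g\to1_F$ in
$L^2$ and $\mu\{0<g<1\}\to0$ when $\eps\to0$. The derivatives of $g$ vanish almost everywhere
outside $\{0<g<1\}$. We claim that
\begin{equation}\label{e_claim}
  |\nabla g|\le C/\eps,\qquad|Xg|\le C\eps\qquad\text{almost everywhere}.
\end{equation}
This gives $\|Xg\|\,\|\nabla g\|\le C\mu\{0<g<1\}\to0$, and so proves the lemma.

Fix a point $u'$ at which $g$ is differentiable and $0<g<1$. Let $u\in F$ realize the minimum.
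Then
\begin{equation}\label{e_apriori}
  |q|\le\eps,\qquad|p|\le\eps^2,\qquad\sqrt\kappa\,[q]\le\eps^2.
\end{equation}

\smallskip\noindent\emph{The variation of $E$.}
Move $x$ and $x'$ with velocities $a$ and $a'$, while $v$ and $v'$ are parallel transported.
Let $J$ be the Jacobi field along the connecting geodesic with $J(0)=a$ and $J(1)=a'$. The
covariant derivative of $q$ is $\dot q=J'(0)$, and the Jacobi equation gives
\begin{equation}\label{e_J}
  |J(s)-(1-s)a-sa'|+|\dot q-(a'-a)|\le C\eps^2(|a|+|a'|).
\end{equation}
By the first variation formula, the derivative of $|q|^2$ is $2\ip{q}{a'-a}$. Commuting the two
covariant derivatives of the transport of $v'$, we find
$\dot p=-\int_0^1R_s(q,J)(v+p)\,ds$. Since $\ip{R_s(q,J)p}{p}=0$, we obtain
\begin{equation}\label{e_variation}
\begin{split}
  \dot E={}&\frac{2\ip{q}{a'-a}}{\eps^2}-\frac{2}{\eps^4}\int_0^1\ip{R_s(q,J)v}{p}\,ds\\
  &+\frac{\kappa}{\eps^4}\Big(2\ip{\cK q}{\dot q}+\ip{(\nabla_a\cK)q}{q}\Big).
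\end{split}
\end{equation}
Here $\nabla_a\cK$ is the covariant derivative of $\cK_u$ under the given motion of $u$.

\smallskip\noindent\emph{The displacement is almost neutral.}
Let $y$ and $b$ be the orthogonal projections of $q$ and $p$ onto $N(u)^\perp$. Then
$\cK q=\cK y$ and $[q]=[y]$. We show that
\begin{equation}\label{e_neutral}
  |b|\le C\eps^3,\qquad|y|\le C\eps^2,\qquad[y]\le C\eps^3,
\end{equation}
by applying Lemma~\ref{l_normal} to $\varphi=E(\cdot,u')$.

First move $u$ in the direction $(0,b)$. Then $q$ is fixed and $\dot p=-b$. The derivative of
$E$ vanishes, so Lemma~\ref{l_sign}(i) and \eqref{e_apriori} give
\[
  2|b|^2\le C\kappa\,|b|\,|q|\,[q]\le C\eps^3|b|.
\]
This is the first bound in \eqref{e_neutral}.

Next move $u$ in the direction $(y,0)$. Then \eqref{e_variation} vanishes for $a=y$, $a'=0$.
Its first term is $-2|y|^2/\eps^2$. For the second term we use \eqref{e_J},
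\eqref{e_apriori} and $R_s=R_0+O(\eps)$. We also use $R(y,y)=0$ and the bound on $b$. This
gives
\begin{align*}
  \int_0^1\ip{R_s(q,J)v}{p}\,ds
  &=\tfrac12\ip{R_0(q-y,y)v}{p-b}+O(\eps^4|y|)\\
  &=O(\eps^3[y]+\eps^4|y|),
\end{align*}
where the last step is Lemma~\ref{l_sign}(ii). By \eqref{e_J} and Lemma~\ref{l_sign}(i), the
bracket in the third term is $-2[y]^2+O(\eps|y|[y])$. With $\alpha=|y|/\eps$ and
$\beta=[y]/\eps^2$, we have thus shown that
\[
  2\alpha^2+2\kappa\beta^2\le C\eps(\alpha+\beta)+C_0\kappa\,\alpha\beta,
\]
where $C_0$ depends only on $M$. Choose $\kappa$ so that $C_0^2\kappa\le4$. The last term is
then at most $\alpha^2+\kappa\beta^2$. Hence $\alpha+\beta\le C\eps$, which completes the proof
of \eqref{e_neutral}. In particular,
\begin{equation}\label{e_small}
  |\cK q|+[q]+[p]\le C\eps^3.
\end{equation}

\smallskip\noindent\emph{The gradient of $g$.}
The function $1-g$ is at most $E(u,\cdot)$ near $u'$, with equality at $u'$. So the two have
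the same gradient at $u'$. Take $a=0$ and $|a'|=1$ in \eqref{e_variation}. By
\eqref{e_apriori} and \eqref{e_small}, each of the three terms is $O(1/\eps)$. This is the
first bound in \eqref{e_claim}.

\smallskip\noindent\emph{The derivative along the flow.}
Since $F$ is invariant, $1-g(\Phi^tu')\le E(\Phi^tu,\Phi^tu')$ for small $|t|$, with equality
at $t=0$. So $-Xg(u')$ is given by \eqref{e_variation} with $a=v$ and $a'=v+p$. The first term
is $2\ip qp/\eps^2=O(\eps)$.

In the second term, $J=v+O(\eps^2)$ by \eqref{e_J}. Write $[\,\cdot\,]_s$ for the seminorm
associated with the transport of $v$ to the point with parameter $s$. The Cauchy--Schwarz
inequality gives
\[
  |\ip{R_s(q,J)v}{p}|\le[q]_s\,[p]_s+C\eps^5.
\]
By Lemma~\ref{l_sign}(i) and \eqref{e_small}, $[q]_s\le C\eps^2$ and $[p]_s\le C\eps^3$. So the
second term is $O(\eps)$.

In the third term, $|\dot q|\le C\eps^2$, so that $\ip{\cK q}{\dot q}=O(\eps^5)$. The parallel
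transport of a neutral vector stays in $\ker\cK$ along the geodesic. Hence the symmetric
operator $\nabla_v\cK$ vanishes on $N(u)$, and
\[
  |\ip{(\nabla_v\cK)q}{q}|=|\ip{(\nabla_v\cK)y}{y}|\le C|y|\,[y]\le C\eps^5
\]
by Lemma~\ref{l_sign}(i) and \eqref{e_neutral}. So the third term is $O(\eps)$ as well. This
proves \eqref{e_claim} and the lemma.
\end{proof}

\end{document}
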